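\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\def\im{\mathop{\rm Im}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}
\def\dv{\mathop{\rm div}\nolimits}
\allowdisplaybreaks

\begin{document}

\title{Finite time blow up without symmetry for the $L^2$ critical boson star and half-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the boson star equation
$$
i\partial_t u=\sqrt{-\Delta+m^2}\,u-(|x|^{-1}*|u|^2)u,\quad (t,x)\in\RR\times\RR^3,\quad m\geq 0 .
$$
Fr\"ohlich and Lenzmann proved gravitational collapse for this model under spherical symmetry. We obtain collapse with no symmetry assumption.

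First, for any $\kappa>0$, we show that every $H^{1/2}$ solution whose energy and momentum satisfy $E+\kappa|P|<0$, and whose mass is close enough to the Chandrasekhar mass, blows up in finite time. This persists on top of an arbitrary background, so that open sets of collapsing data exist at every supercritical mass.

Second, under a discrete symmetry, we prove blow up for all negative energy solutions in an explicit range of masses, for instance up to twice the critical mass for even data. The arguments also apply to the $L^2$ critical half-wave equation, and they cover its radial solutions of any mass in dimensions $d\geq2$.

The main tool is a monotonicity formula for a nonlocal virial functional, localized in a window which follows the core of the solution and shrinks to a point. No spectral information on the ground state is used.
\end{abstract}

\section{Introduction}
This paper concerns singularity formation for the equation
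\begin{equation}\label{eq}
i\partial_t u=Hu-V_u\,u,\qquad H=\sqrt{-\Delta+m^2},\qquad (t,x)\in\RR\times\RR^d,
\end{equation}
in the following two cases:
\begin{align*}
&\text{(BS)}&& d=3,\quad m\geq0,&& V_u=|x|^{-1}*|u|^2,&& \sigma=1;\\
&\text{(HW)}&& d\geq1,\quad m=0,&& V_u=|u|^{2/d},&& \sigma=1/d.
\end{align*}
The first is the boson star equation, the mean field limit of a system of gravitating relativistic bosons (Elgart and Schlein \cite{ES}). The second is the critical half-wave equation. Set
$$
K(u)=\||D|^{\frac12}u\|_{L^2}^2,\qquad W(u)=\frac1{1+\sigma}\int V_u|u|^2 .
$$
The flow preserves the mass, the energy and the momentum
$$
M(u)=\int|u|^2,\qquad E(u)=\|H^{\frac12}u\|_{L^2}^2-W(u),\qquad P(u)=\im\int\bar u\,\nabla u .
$$
If $u$ solves \eqref{eq}, then $\lambda^{d/2}u(\lambda t,\lambda x)$ solves \eqref{eq} with $m$ replaced by $\lambda m$, and has the same mass. Both problems are thus $L^2$ critical. The critical mass $M_c$ is defined as the best constant in the Gagliardo--Nirenberg inequality
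\begin{equation}\label{gn}
W(u)\leq\Big(\frac{M(u)}{M_c}\Big)^{\sigma}K(u).
\end{equation}
For (BS) it is the Chandrasekhar mass, see Lieb and Yau \cite{LY}.

We use the following Cauchy theory, due to Lenzmann \cite{Le} for (BS) and to Krieger, Lenzmann and Rapha\"el \cite{KLR} for (HW) with $d=1$. Each $u_0\in H^{1/2}$ generates a unique maximal solution $u\in C([0,T),H^{1/2})$, and $K(u(t))\to+\infty$ as $t\to T$ if $T<+\infty$. The solution depends continuously on $u_0$, so that $T$ is lower semicontinuous. If $u_0\in H^1$, then $u\in C([0,T),H^1)$. By \eqref{gn}, $T=+\infty$ when $M(u_0)<M_c$.

For (HW) with $d\geq2$, we do not rely on any Cauchy theory. In this case we take $u_0\in H^1$, and \emph{blow up in finite time} means that no solution in $C([0,+\infty),H^1)$ has initial value $u_0$ (no invariant one, in Theorem \ref{TH2}).

\subsection{Blow up without symmetry}
Fr\"ohlich and Lenzmann \cite{FL} proved that smooth, compactly supported, radial data with negative energy blow up in finite time for (BS). Properties of singular solutions were then studied by Lenzmann and Lewin \cite{LL}. The proof in \cite{FL} differentiates the relativistic variance $\sum_j\|H^{1/2}(x_ju)\|_{L^2}^2$, and it controls the contribution of the potential by Newton's theorem. Spherical symmetry is essential in this step. To our knowledge, collapse without symmetry has remained open since then, and it was not known whether any collapsing solution is stable under small perturbations of its initial value. Our first result answers both questions.

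\begin{theorem}[Finite time blow up without symmetry]\label{TH1}
For every $\kappa>0$ there exists $\delta>0$, independent of $m$, such that the following holds. Let $w\in H^{1/2}$ satisfy
\begin{equation}\label{hyp}
M(w)<M_c+\delta\quad\text{and}\quad E(w)+\kappa|P(w)|<0 .
\end{equation}
\begin{itemize}
\item[\rm (i)] The solution of \eqref{eq} with initial value $w$ blows up in finite time.
\item[\rm (ii)] Consider {\rm (BS)}, or {\rm (HW)} with $d=1$, and let $g\in H^{1/2}$ be arbitrary. For all small $\lambda>0$, the function $g+\lambda^{-d/2}w(\cdot/\lambda)$ has a neighborhood in $H^{1/2}$ which consists of data blowing up in finite time.
\end{itemize}
\end{theorem}

Condition \eqref{hyp} is open, and it requires no decay at infinity. When $P(w)=0$, its second part is just $E(w)<0$. By the definition of $M_c$ and scaling, \eqref{hyp} is satisfied by real functions in $C_c^\infty$ of any mass in $(M_c,M_c+\delta)$. Taking $g$ supported away from the origin in (ii), we find that \emph{for every $M>M_c$, there are data of mass $M$ in the interior of the set of collapsing data.} The threshold $M_c$ is optimal for this property.

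For the nonlinear Schr\"odinger equation, the regime of slightly supercritical mass was described by Merle and Rapha\"el \cite{MR}, by means of a spectral property of the ground state. Lan \cite{La} carried this approach over to the dispersion $|D|^\alpha$ in one dimension, for $\alpha$ close to $2$. For (HW) with $d=1$, a minimal mass blow up solution is constructed in \cite{KLR}, and finite time blow up at negative energy is the subject of a recent preprint of Park \cite{Pa}. The one-dimensional case of Theorem \ref{TH1} (i) may overlap with \cite{Pa}, and we claim no priority for it.

\subsection{Blow up at large mass under a symmetry assumption}
Boulenger, Himmelsbach and Lenzmann \cite{BHL} introduced a localized virial identity for the fractional Schr\"odinger equation with dispersion $|D|^\alpha$. In the $L^2$ critical case, for radial solutions of negative energy with $d\geq2$ and $1<\alpha<2$, they obtained blow up in finite or infinite time. Nguyen and Dinh \cite{ND} recently showed that the time is finite. The half-wave case $\alpha=1$ is outside the range of these theorems. Our second result treats this case, and it also allows finite symmetry groups. Let
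$$
\gamma=(1+\sigma)^{1/\sigma}\in[2,e).
$$
Thus $\gamma=2$ for (BS), and for (HW) with $d=1$.

\begin{theorem}[Finite time blow up for invariant solutions]\label{TH2}
Let $k\geq2$ be an integer, and let $\Gamma$ be a subgroup of $O(d)$ such that the orbit of every $x\neq0$ has at least $k$ points. If $u_0\in H^{1/2}$ is $\Gamma$-invariant and
$$
E(u_0)<0,\qquad M(u_0)<\Big(1+\frac k\gamma\Big)M_c,
$$
then the solution of \eqref{eq} with initial value $u_0$ blows up in finite time.
\end{theorem}

For (BS) and the one-dimensional half-wave equation, this covers all even data with negative energy and $M<2M_c$. For radial data and $d\geq2$, the integer $k$ is arbitrary, so there is no restriction on the mass.

\begin{remark}
We do not prove that every negative energy solution blows up. The equation has neither Galilean nor Lorentz invariance. For $m=0$, the virial identity for a wave traveling at velocity $c$ formally gives $E=c\cdot P$, and we do not know that $c\cdot P\geq0$ for all localized solutions. This is why the momentum appears in \eqref{hyp}, and why our assumptions are designed to prevent the core from splitting. We also obtain no information on the blow up rate.
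\end{remark}

Our starting point is the monotonicity argument of Kenig, Martel and Robbiano \cite[Section 4]{KMR} for dispersion generalized Benjamin--Ono equations. For an increasing weight $\varphi$ with algebraic tails, they show that the terms $\int(|D|^\alpha u)\varphi u_x$ and $\int(|D|^\alpha u)\varphi'u$ produce the positive quantity $\||D|^{\alpha/2}(\sqrt{\varphi'}u)\|_{L^2}^2$, with errors involving only the mass. They then let the weight move relative to the soliton, and absorb the nonlinearity where the solution is small. The same quadratic terms govern the flux of momentum in \eqref{eq}. We adapt the idea as follows.
\begin{itemize}
\item \emph{The weight.} We use a truncated virial field whose defect from the exact one has a gradient vanishing linearly at the center of the core. The nonlocal commutator is computed by harmonic extension, as in Kenig and Martel \cite{KM}; see also the resolvent formula of \cite{BHL}. Absorbing the nonlinear error into the defect goes back to Ogawa and Tsutsumi \cite{OT}, and the leftover kinetic energy is also exploited in \cite{ND}. With linear vanishing, the core costs $O(1/R)$ in a window of size $R$, however concentrated it is, and the gain controls the functional itself.
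\item \emph{The shrinking window.} For dispersion of order one, the resulting differential inequality is linear, and a fixed window only gives exponential growth. However, the inequality remains true when the window closes at a small constant speed. This gives a contradiction in finite time.
\item \emph{The center.} Near the critical mass, the solution is almost real up to a phase, so its mass flux is small. This provides a slowly moving center without modulation theory.
\end{itemize}

\subsection{Plan of the paper}
Section 2 contains a localized form of \eqref{gn} and two consequences. The monotonicity formula is established in Section 3. In Section 4, we deduce a bound on the time of existence, and then Theorems \ref{TH2} and \ref{TH1}.

\section{Variational estimates}
\subsection{Notation and elementary bounds}
No constant below depends on $m$. For $\ell>0$ and a real vector field $b$, we set
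$$
\mu_\ell(f)=\sup_{a\in\RR^d}\int_{B(a,\ell)}|f|^2,\qquad P_b(f)=\im\int\bar f\,b\cdot\nabla f .
$$
The classical formula
\begin{equation}\label{gag}
K(f)=c_d\iint\frac{|f(x)-f(x')|^2}{|x-x'|^{d+1}}\,dx\,dx'
\end{equation}
gives, for $h$ bounded and Lipschitz,
\begin{equation}\label{prod}
K(hf)^{\frac12}\leq\|h\|_{L^\infty}K(f)^{\frac12}+C\big(\|h\|_{L^\infty}\|\nabla h\|_{L^\infty}M(f)\big)^{\frac12}.
\end{equation}
Since $|P_b(f)|\leq K(bf)^{1/2}K(f)^{1/2}$, it follows that
\begin{equation}\label{mom}
|P_b(f)|\leq C\big(\|b\|_{L^\infty}K(f)+\|\nabla b\|_{L^\infty}M(f)\big).
\end{equation}
The functional $W(f)$ is nondecreasing in $|f|$, and $W^{1/(2+2\sigma)}$ is a norm. For (BS), this is because $W(f)^{1/4}=c\|(|x|^{-2}*|f|^2)^{1/2}\|_{L^4}$. Note also that $E\geq K-W$.

Fix $\theta\in C_c^\infty(B(0,2))$ with $0\leq\theta\leq1$ and $\theta=1$ on $B(0,1)$, and let $\theta_{a,\ell}(x)=\theta((x-a)/\ell)$. The symbol of $H$ is $1$-Lipschitz, so Young's inequality on the Fourier side yields
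\begin{equation}\label{comm}
\|[H,\theta_{a,\ell}]\|_{L^2\to L^2}\leq C\int|\xi|\,|\widehat{\theta_{a,\ell}}(\xi)|\,d\xi\leq\frac C\ell .
\end{equation}
An $H^1$ \emph{solution} on an interval $I$ is a solution in $C(I,H^1)$. By Sobolev embedding, it belongs to $C^1(I,L^2)$, and it conserves $M$, $E$ and $P$.

\subsection{Localized Gagliardo--Nirenberg inequality and consequences}
The next three lemmas are variants of standard concentration estimates.

\begin{lemma}\label{le:gn}
For every $\eps>0$ there exists $C_\eps$ such that, for all $f\in H^{1/2}$ and $\ell>0$,
$$
W(f)\leq e^\eps\Big(\frac{\mu_\ell(f)}{M_c}\Big)^\sigma K(f)+\frac{C_\eps}\ell M(f)^{1+\sigma}.
$$
\end{lemma}
\begin{proof}
By scaling, we take $\ell=1$. Choose a nonzero $\zeta\in C_c^\infty(B(0,1))$ with $0\leq\zeta\leq1$ and $\int\zeta^2\leq e^\eps\int\zeta^4$, and let $f_a=\zeta(\cdot-a)f$. Then
$$
\int W(f_a)\,da\geq W(f)\int\zeta^4-C_\eps M(f)^{1+\sigma}.
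$$
For (HW), this follows from $\zeta^{2+2\sigma}\geq\zeta^4$. For (BS), it follows from
$\int\zeta^2(x-a)\zeta^2(x'-a)\,da\geq\int\zeta^4-C_\eps|x-x'|$.
Next, $W(f_a)\leq(\mu_1(f)/M_c)^\sigma K(f_a)$ by \eqref{gn}. Finally, with the unitary Fourier transform,
$$
\int K(f_a)\,da=\iint|\xi+\xi'|\,|\hat f(\xi)|^2|\hat\zeta(\xi')|^2d\xi\,d\xi'\leq K(f)\int\zeta^2+K(\zeta)M(f).
$$
The lemma follows from these three inequalities.
\end{proof}

\begin{lemma}\label{le:conc}
For all $\eps,N>0$ there exist $\delta,A>0$ such that, if $M(f)\leq N$ and $0<K(f)\leq(1+\delta)W(f)$, then for some $z\in\RR^d$,
$$
\int_{B(z,A/K(f))}|f|^2\geq M_c-\eps .
$$
\end{lemma}
\begin{proof}
Lemma \ref{le:gn} with $\ell=A/K(f)$ gives
$(1+\delta)^{-1}\leq e^{\delta}(\mu_\ell(f)/M_c)^\sigma+C_\delta N^{1+\sigma}/A$.
It suffices to take $\delta$ small and then $A$ large.
\end{proof}

\begin{lemma}\label{le:real}
For every $\eps>0$ there exists $\delta>0$ such that, if $M(f)\leq M_c+\delta$ and $0<K(f)\leq(1+\delta)W(f)$, then $\|\im(e^{-i\omega}f)\|_{L^2}\leq\eps$ for some $\omega\in\RR$.
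\end{lemma}
\begin{proof}
Suppose that $(f_n)$ is a sequence of counterexamples with $\delta_n\to0$. By scaling, translation and Lemma \ref{le:conc}, we may assume that $K(f_n)=1$ and that a fixed ball $B$ carries mass at least $\frac34M_c$. For any small $\eps'>0$ and $n$ large, Lemma \ref{le:conc} gives another ball, with radius depending only on $\eps'$, which carries mass at least $M_c-\eps'$. This ball must meet $B$. Thus $(|f_n|^2)$ is tight, and by Rellich's theorem a subsequence of $(f_n)$ converges in $L^2$ to some $f$, with $M(f)\leq M_c$ and $K(f)\leq1$.

By \eqref{gn}, $W(f_n-f)\to0$, and so $W(f)\geq1$. Using \eqref{gn} and \eqref{gag}, we get
$$
1\leq W(|f|)\leq K(|f|)\leq K(f)\leq1 .
$$
By \eqref{gag}, the equality $K(|f|)=K(f)$ forces $f(x)\overline{f(x')}\geq0$ almost everywhere. Hence $f=e^{i\omega}|f|$, which is a contradiction.
\end{proof}

\section{Monotonicity of a localized virial functional}
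For $R>0$, define
$$
\varphi_R(x)=\frac{Rx}{R+|x|},\qquad\chi(x)=\frac{|x|}{R+|x|},\qquad\beta(x)=x-\varphi_R(x)=\chi(x)\,x .
$$
With $\hat x=x/|x|$, we have
\begin{equation}\label{weights}
\varphi_R=R\chi\hat x,\qquad\partial_R\varphi_R=\chi^2\hat x,\qquad D\beta=\chi\,{\rm Id}+\chi(1-\chi)\,\hat x\otimes\hat x .
\end{equation}
In particular,
\begin{equation}\label{weights2}
\chi\,{\rm Id}\leq D\beta\leq2\chi\,{\rm Id},\qquad\dv\beta=(d+1)\chi-\chi^2,\qquad|\nabla\chi|\leq\frac1R .
\end{equation}

\begin{definition}[Single core]
Let $\mu,A,R_0>0$ and $\eta\in(0,1]$. We say that $f\in H^{1/2}\setminus\{0\}$ has a \emph{single core} at $z$, with parameters $(\mu,A,\eta,R_0)$, if
$$
|a-z|\geq\frac A{K(f)}\quad\Longrightarrow\quad\int_{B(a,\,\eta\min(|a-z|,R_0))}|f|^2\leq\mu .
$$
\end{definition}

\begin{proposition}[Monotonicity]\label{PR:1}
Let $0<\mu<M_c/\gamma$. There exist $\kappa_0,c_0>0$ depending only on $\mu$ and, for all $A,N>0$ and $\eta\in(0,1]$, a constant $C_0=C_0(\mu,A,\eta,N)$, such that the following holds for any $R_0>0$.

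Let $u$ be an $H^1$ solution of \eqref{eq} on $I$ with $M(u)\leq N$. Let $X:I\to\RR^d$ and $R:I\to(0,R_0]$ be $\kappa_0$-Lipschitz. Assume that for all $t\in I$, $u(t)$ has a single core at $X(t)$ with parameters $(\mu,A,\eta,R_0)$. Then
$$
J(t)=\im\int\bar u(t,x)\,\varphi_{R(t)}(x-X(t))\cdot\nabla u(t,x)\,dx
$$
is locally Lipschitz, and almost everywhere
\begin{equation}\label{mono}
J'(t)\leq E(u)-X'(t)\cdot P(u)+\frac{C_0-c_0|J(t)|}{R(t)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal A=-i(\varphi_R\cdot\nabla+\frac12\dv\varphi_R)$. This operator is symmetric, it is bounded from $H^1$ to $L^2$, and $P_{\varphi_R}(f)=(\mathcal Af|f)$, where $(\cdot|\cdot)$ is the $L^2$ scalar product. The map $(z,R)\mapsto\varphi_R(\cdot-z)$ is $C^1$ with values in $L^\infty$, and $u\in C(I,H^1)\cap C^1(I,L^2)$. Hence $J$ is locally Lipschitz, and it is differentiable wherever $X$ and $R$ are. Fix such a time, and translate so that $X(t)=0$. By \eqref{weights},
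$$
J'=2\re(\mathcal Au|-iHu)-\int V_u\dv(\varphi_R|u|^2)-X'\cdot P(u)+P_b(u),\qquad b=D\beta\,X'+R'\chi^2\hat x .
$$
After integration by parts, the second term equals $-W(u)+W_\beta(u)$, where
\begin{align*}
W_\beta(u)&=\frac12\iint\frac{(\beta(x)-\beta(x'))\cdot(x-x')}{|x-x'|^3}|u(x)|^2|u(x')|^2dx\,dx'&&\text{for (BS)},\\
W_\beta(u)&=\frac1{d+1}\int\dv\beta\,|u|^{2+\frac2d}&&\text{for (HW)}.
\end{align*}
We introduce the extension of $u$ to the upper half space and its weighted energy,
$$
U(\cdot,y)=e^{-yH}u,\qquad G=\iint\chi(x)\,|\nabla_{x,y}U|^2\,dx\,dy .
$$
Integrals involving $U$ are over $\RR^d\times(0,+\infty)$. We need three estimates, valid for any $u\in H^1$ and $R>0$.

\begin{lemma}\label{le:kin}
One has $\displaystyle 2\re(\mathcal Au|-iHu)\leq\|H^{\frac12}u\|_{L^2}^2-G+\frac{CM(u)}R$.
\end{lemma}

\begin{lemma}\label{le:mom}
If $|b|+|x||\nabla b|\leq\chi$ on $\RR^d\setminus\{0\}$, then $\displaystyle|P_b(u)|\leq C\Big(G+\frac{M(u)}R\Big)$.
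\end{lemma}

\begin{lemma}\label{le:pot}
Let $\mu<M_c/\gamma$. There exists $\vartheta=\vartheta(\mu)<1$ such that, if $M(u)\leq N$, $R\leq R_0$ and $u$ has a single core at $0$ with parameters $(\mu,A,\eta,R_0)$, then
$$
W_\beta(u)\leq\vartheta G+\frac{C(\mu,A,\eta,N)}R .
$$
\end{lemma}

We first show that these lemmas imply \eqref{mono}. By \eqref{weights}, Lemma \ref{le:mom} applies, up to a constant factor, to the columns of $D\beta$ and to $\chi^2\hat x$. Therefore
$$
J'\leq E(u)-X'\cdot P(u)-(1-\vartheta-C\kappa_0)G+\frac{C(\mu,A,\eta,N)}R .
$$
We fix $\kappa_0$ so that $C\kappa_0\leq\frac12(1-\vartheta)$. Lemma \ref{le:mom} also applies to $\varphi_R/R=\chi\hat x$, and it gives $|J|\leq C(RG+N)$. Using this as a lower bound for $G$, we obtain \eqref{mono}.
\end{proof}

It remains to prove the three lemmas. By subordination to the heat semigroup, the kernel of $e^{-yH}$ is positive and bounded by the Poisson kernel $\mathcal P_y$. Thus $|U(\cdot,y)|\leq\mathcal P_y*|u|$, and by the maximal theorem,
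\begin{equation}\label{max}
\|u^*\|_{L^2}^2\leq CM(u),\qquad\text{where }u^*(x)=\sup_{y>0}|U(x,y)| .
\end{equation}

\begin{proof}[Proof of Lemma \ref{le:kin}]
Let $q(y)=2\re(\mathcal AU|-iHU)$. This function is continuous on $[0,+\infty)$ and tends to $0$ at infinity. Since $\mathcal A$ is symmetric,
$$
-q'(y)=2\re(\mathcal AU|-iH^2U)=2\re(\mathcal AU|i\Delta_xU).
$$
The last expression is the usual virial form for the Laplacian. Integrating in $y$, we obtain
\begin{equation}\label{vir}
2\re(\mathcal Au|-iHu)=2\iint({\rm Id}-D\beta)\nabla_xU\cdot\nabla_x\bar U+\frac12\iint(\Delta\dv\beta)|U|^2 .
\end{equation}

We claim that the last term is $O(M(u)/R)$. If $d\geq2$, then $|\Delta\dv\beta|\leq C/(R|x|)$ by \eqref{weights2}. Hardy's inequality $\int|x|^{-1}|f|^2\leq CK(f)$ and the bound $\int_0^\infty K(U(\cdot,y))\,dy\leq\frac12M(u)$ give the claim. If $d=1$, then $\beta'''$ is a measure of total variation $C/R$. Since $\mathcal P_y(x)\leq C/(y+|x|)$, Hilbert's inequality gives $\sup_x\int_0^\infty|U(x,y)|^2dy\leq CM(u)$, and the claim follows again.

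By Plancherel's theorem, $2\iint(|\nabla_xU|^2+m^2|U|^2)=\|H^{1/2}u\|_{L^2}^2$. From \eqref{vir}, $D\beta\geq\chi\,{\rm Id}$ and $\chi\leq1$, we deduce
\begin{equation}\label{vir2}
2\re(\mathcal Au|-iHu)\leq\|H^{\frac12}u\|_{L^2}^2-2\iint\chi\big(|\nabla_xU|^2+m^2|U|^2\big)+\frac{CM(u)}R .
\end{equation}
To recover the derivative in $y$, set
$$
h(y)=\int\chi\big(|\partial_yU|^2-|\nabla_xU|^2-m^2|U|^2\big)dx .
$$
Since $\partial_y^2U=(-\Delta_x+m^2)U$, we have $h'(y)=2\re\int\partial_y\bar U\,\nabla\chi\cdot\nabla_xU\,dx$. Moreover $yh(y)\to0$ as $y\to0$ and as $y\to+\infty$. Hence
$$
\Big|\int_0^\infty h\,dy\Big|=\Big|\int_0^\infty yh'\,dy\Big|\leq\frac2R\int_0^\infty y\|HU\|_{L^2}^2\,dy=\frac{M(u)}{2R}.
$$
Therefore $G\leq2\iint\chi(|\nabla_xU|^2+m^2|U|^2)+M(u)/(2R)$, and we conclude by \eqref{vir2}.
\end{proof}

For the two other lemmas, we decompose $u$ on thin annuli. Let $0<\eps\leq\frac14$. Choose a nonzero $\psi\in C_c^\infty((-\eps,\eps))$ with $0\leq\psi\leq1$ and $\int\psi^2\leq e^\eps\int\psi^4$. For $\tau\in\RR$, set
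$$
\psi_\tau(x)=\psi(\log|x|-\tau),\qquad u_\tau=\psi_\tau u,\qquad\chi_\tau=\frac{e^\tau}{R+e^\tau},\qquad d\nu=\frac{d\tau}{\int\psi^2}.
$$
Then $|\nabla\psi_\tau|\leq C_\eps e^{-\tau}$ and $\chi_\tau e^{-\tau}\leq1/R$. On the support of $\psi_\tau$, we have $e^{-\eps}\leq\chi/\chi_\tau\leq e^\eps$. Consequently, for $x\neq0$,
\begin{equation}\label{part}
\int\psi_\tau^2(x)\,d\nu=1,\qquad\chi(x)\leq e^{2\eps}\int\chi_\tau\psi_\tau^4(x)\,d\nu .
\end{equation}
Recall that $K(f)\leq\iint|\nabla_{x,y}F|^2$ for every $H^1$ extension $F$ of $f$ to the half space. Taking $F=\psi_\tau(x)(1-ye^{-\tau})_+U$, we find
$$
K(u_\tau)\leq e^\eps\iint\psi_\tau^2|\nabla_{x,y}U|^2+C_\eps e^{-\tau}\int_{{\rm supp}\,\psi_\tau}(u^*)^2 .
$$
We multiply by $\chi_\tau$, integrate in $\tau$ and use \eqref{max}. This gives
\begin{equation}\label{trace}
\int\chi_\tau K(u_\tau)\,d\nu\leq e^{2\eps}G+\frac{C_\eps M(u)}R .
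\end{equation}

\begin{proof}[Proof of Lemma \ref{le:mom}]
Take $\eps=\frac14$. Since $\psi_\tau$ is real, \eqref{part} gives $P_b(u)=\int P_b(u_\tau)\,d\nu$. In $P_b(u_\tau)$, we may replace $b$ by a field $b_\tau$ cut off to the annulus $|\log|x|-\tau|\leq1$, with $\|b_\tau\|_{L^\infty}+e^\tau\|\nabla b_\tau\|_{L^\infty}\leq C\chi_\tau$. By \eqref{mom},
$$
|P_b(u_\tau)|\leq C\chi_\tau K(u_\tau)+\frac CRM(u_\tau).
$$
The result follows by integration, using \eqref{trace} and \eqref{part}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:pot}]
Since $\mu<M_c/\gamma$, we can fix $\eps\in(0,\frac14]$ such that
$$
\vartheta:=e^{5\eps}(1+\sigma)(\mu/M_c)^\sigma<1 .
$$
In this proof, $C$ may depend on $\mu,A,\eta,N$. We first check that
\begin{equation}\label{wbeta}
W_\beta(u)\leq e^{2\eps}(1+\sigma)\int\chi_\tau W(u_\tau)\,d\nu+\frac CR .
\end{equation}
For (HW), \eqref{weights2} gives $W_\beta(u)\leq\int\chi|u|^{2+2\sigma}$. Then \eqref{wbeta} follows from \eqref{part} and $\psi_\tau^4\leq\psi_\tau^{2+2\sigma}$. For (BS), \eqref{weights2} gives $|\beta(x)-\beta(x')|\leq2(\chi(x)+|x-x'|/R)|x-x'|$, so that
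$$
W_\beta(u)\leq\iint\frac{\chi(x)|u(x)|^2|u(x')|^2}{|x-x'|}dx\,dx'+\frac{N^2}R .
$$
We insert \eqref{part} and use
$$
\chi_\tau\psi_\tau^4(x)\leq\chi_\tau\psi_\tau^2(x)\psi_\tau^2(x')+\frac CR\,\psi_\tau^2(x)|x-x'| .
$$
This proves \eqref{wbeta}.

Let $r_0=2A/K(u)$. The part of the integral in \eqref{wbeta} coming from the core is estimated by \eqref{gn}:
$$
\int_{e^\tau\leq r_0}\chi_\tau W(u_\tau)\,d\nu\leq W(u)\int_{e^\tau\leq r_0}\frac{e^\tau}R\,d\nu\leq\frac{CW(u)}{RK(u)}\leq\frac CR .
$$
For $e^\tau>r_0$, let $\ell=\frac\eta8R\chi_\tau\leq\frac\eta8\min(e^\tau,R_0)$. If $B(a,\ell)$ meets the support of $\psi_\tau$, then $|a|\geq\frac12e^\tau\geq A/K(u)$ and $\ell\leq\eta\min(|a|,R_0)$. The single core property thus gives $\mu_\ell(u_\tau)\leq\mu$. By Lemma \ref{le:gn},
$$
\chi_\tau W(u_\tau)\leq e^\eps(\mu/M_c)^\sigma\chi_\tau K(u_\tau)+\frac CRM(u_\tau).
$$
We integrate in $\tau$ and conclude by \eqref{trace} and \eqref{wbeta}.
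\end{proof}

\section{Finite time blow up in the energy space}
\subsection{A bound on the time of existence}

\begin{proposition}\label{PR:2}
Let $0<\mu<M_c/\gamma$ and $0\leq\kappa\leq\kappa_0(\mu)$. For all $A,N,e_0>0$ and $\eta\in(0,1]$, there exist $R_0,T_*>0$ such that no $H^1$ solution of \eqref{eq} on $[0,T_*]$ has both of the following properties.
\begin{itemize}
\item[\rm (a)] $M(u)+K(u(0))\leq N$ and $E(u)+\kappa|P(u)|\leq-e_0$.
\item[\rm (b)] For some $\kappa$-Lipschitz curve $X$ and all $t\in[0,T_*]$, $u(t)$ has a single core at $X(t)$ with parameters $(\mu,A,\eta,R_0)$.
\end{itemize}
\end{proposition}
\begin{proof}
The constant $C_0$ of Proposition \ref{PR:1} does not depend on $R_0$, so we may set $R_0=2C_0/e_0$. By \eqref{mom} and (a), if $R(0)=R_0$ then $|J(0)|\leq J_0:=C(R_0+1)N$. Let
$$
t_1=\frac2{e_0}\Big(J_0+\frac{2C_0}{c_0}\Big),\qquad T_*=t_1+\frac{R_0}{\kappa_0},\qquad R(t)=\min\big(R_0,\kappa_0(T_*-t)\big).
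$$
Suppose that $u$ satisfies (a) and (b), and apply \eqref{mono} on $[0,T_*)$.

On $[0,t_1]$ we have $R=R_0$ and $J'\leq-\frac12e_0$. Hence $J(t_1)\leq-2C_0/c_0$. Since $J'<0$ almost everywhere on the set where $J<-C_0/c_0$, the bound $J\leq-2C_0/c_0$ persists on $[t_1,T_*)$. On this interval, \eqref{mono} gives
$$
J'(t)\leq-\frac{C_0}{\kappa_0(T_*-t)},
$$
so that $J(t)\to-\infty$ as $t\to T_*$. On the other hand, $|J(t)|\leq R(t)\|u(t)\|_{H^1}^2\to0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{TH2}}
Fix $N_1$, $N$ and $e_0>0$ such that
\begin{equation}\label{open}
M(u_0)<N_1<(1+k/\gamma)M_c,\qquad M(u_0)+K(u_0)<N,\qquad E(u_0)<-e_0 .
\end{equation}
Since $k,\gamma\geq2$, we have $1+k/\gamma\leq k$. Thus, for $\eps>0$ small,
$$
k(M_c-\eps)>N_1\quad\text{and}\quad\mu:=\frac{N_1-M_c+\eps}k<\frac{M_c}\gamma .
$$
Here $\mu>0$, because negative energy implies $M(u_0)>M_c$. By compactness of the unit sphere, there exists $\eta\in(0,\frac12]$ such that for every $a\neq0$, the ball $B(a,\eta|a|)$ has $k$ pairwise disjoint images under $\Gamma$.

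Let $u$ be a $\Gamma$-invariant $H^1$ solution whose initial value satisfies \eqref{open}. Fix $t$, and write $K=K(u(t))$. Since $K<W(u(t))$, Lemma \ref{le:conc} provides a ball $B(z,A/K)$ carrying mass at least $M_c-\eps$, with $A=A(\eps,N_1)$. If we had $\eta|z|\geq A/K$, this ball would have $k$ disjoint images, and the total mass would exceed $N_1$. So it is contained in $B(0,A'/K)$, where $A'=A(1+1/\eta)$.

If $|a|\geq2A'/K$, the $k$ disjoint images of $B(a,\eta|a|)$ lie outside $B(0,A'/K)$. Each of them therefore carries mass at most $\mu$. Thus $u(t)$ has a single core at $0$ with parameters $(\mu,2A',\eta,R_0)$, for any $R_0$. By Proposition \ref{PR:2} with $\kappa=0$ and $X=0$, the solution cannot exist on $[0,T_*]$, where $T_*$ depends only on $\Gamma$, $N_1$, $N$ and $e_0$.

This proves the theorem for $H^1$ data. If $u_0\in H^{1/2}$, in the cases covered by the Cauchy theory, we convolve $u_0$ with radial mollifiers. The resulting solutions are invariant by uniqueness, and their initial values eventually satisfy \eqref{open}. By lower semicontinuity, the time of existence of $u_0$ is at most $T_*$. \qed

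\subsection{Proof of Theorem \ref{TH1}}
Let $\mu=M_c/4<M_c/\gamma$. Condition \eqref{hyp} becomes weaker when $\kappa$ decreases, so we may assume $\kappa\leq\kappa_0(\mu)$. Both parts of the theorem rest on the next lemma.

\begin{lemma}\label{le:main}
There exists $\delta=\delta(\kappa)>0$ with the following property. Let $w\in H^{1/2}$ with $M(w)<M_c+\delta$. Let $u_n$ be $H^1$ solutions of \eqref{eq} on $[0,T_n]$, where $m$ may depend on $n$. Assume that for some $N,e_0>0$,
$$
K(u_n(0)-w)\to0,\qquad M(u_n)+K(u_n(0))\leq N,\qquad E(u_n)+\kappa|P(u_n)|\leq-e_0 .
$$
Then the sequence $(T_n)$ is bounded.
\end{lemma}

We first deduce the theorem. If (i) failed, then by lower semicontinuity there would be $H^1$ solutions $u_n$ on $[0,n]$ with $u_n(0)\to w$ in $H^{1/2}$. (When $w\in H^1$, the global solution itself can be used.) This contradicts Lemma \ref{le:main}.

If (ii) failed, there would be a sequence $\lambda_n\to0$ such that $g+\lambda_n^{-d/2}w(\cdot/\lambda_n)$ is a limit of data of global solutions. We rescale and approximate by $H^1$ data. This gives $H^1$ solutions $u_n$ on $[0,n]$ of \eqref{eq}, with $m$ replaced by $\lambda_nm$, such that
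$$
\|u_n(0)-w-\lambda_n^{d/2}g(\lambda_n\cdot)\|_{H^{1/2}}\to0 .
$$
Their masses are bounded, and $K(u_n(0)-w)\to0$. By \eqref{gn}, $W(u_n(0))\to W(w)$. Since $\sqrt{|\xi|^2+\lambda_n^2m^2}\leq|\xi|+\lambda_nm$, we obtain
$$
\limsup_{n\to+\infty}\big(E(u_n)+\kappa|P(u_n)|\big)\leq K(w)-W(w)+\kappa|P(w)|<0 .
$$
This again contradicts Lemma \ref{le:main}. Only the lemma is left to prove.

\begin{proof}[Proof of Lemma \ref{le:main}]
We verify property (b) of Proposition \ref{PR:2} in four steps.

\medskip
\noindent\textbf{Step 1.} Choice of the constants.
Let $C_1$ be the constant appearing in \eqref{zz} below, which depends only on $d$ and $M_c$. Fix $0<\eps\leq M_c/20$ with $\sqrt d\,C_1\eps\leq\kappa$. Take $\delta\in(0,\eps]$ and $A$ such that the conclusions of Lemmas \ref{le:conc} and \ref{le:real} hold, with this $\eps$, whenever
\begin{equation}\label{near}
M(f)\leq M_c+\delta,\qquad0<K(f)\leq(1+\delta)W(f).
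\end{equation}
Let $A'=4(1+4\sqrt d)A$. Let $R_0$ and $T_*$ be given by Proposition \ref{PR:2} for $\mu$, $\kappa$, $A'$, $N$, $e_0$ and $\eta=\frac12$.

Suppose that $T_n\geq T_*$ along a subsequence. We write $u=u_n$ and introduce a large length $L\geq8R_0$. The symbol $o(1)$ denotes a quantity which tends to $0$, uniformly on $[0,T_*]$, when first $n\to+\infty$ and then $L\to+\infty$. All statements below are for $L$ large and then $n$ large.

\medskip
\noindent\textbf{Step 2.} Separation of the core from the background.
Let $v=\theta_{0,L}u$ and $\tilde v=u-v$. For all $a$ and $\ell$,
\begin{equation}\label{eqv}
i\partial_t(\theta_{a,\ell}u)=(H-V_u)(\theta_{a,\ell}u)+[\theta_{a,\ell},H]u .
\end{equation}
By \eqref{comm}, it follows that $|\frac d{dt}M(\theta_{a,\ell}u)|\leq CN/\ell$. By the Gagliardo--Nirenberg inequality, $u_n(0)-w\to0$ in $L^{2+2/d}$, and so $\mu_{2L}(u_n(0)-w)\to0$ for fixed $L$. If $B(a,L/8)$ meets the support of $1-\theta_{0,L}$, then $\theta_{a,L/8}$ is supported in $\{|x|\geq L/2\}$, where the mass of $w$ is $o(1)$. Therefore, on $[0,T_*]$,
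\begin{equation}\label{split}
M(v)\leq M(w)+o(1),\qquad\mu_{L/8}(\tilde v)=o(1).
\end{equation}

By the assumption on the energy and \eqref{gn},
$$
K(u)+e_0\leq W(u)\leq(N/M_c)^\sigma K(u).
$$
In particular $K(u)$ is bounded below, independently of $t$ and $n$. By \eqref{prod}, both $K(v)$ and $K(\tilde v)$ are at most $(1+o(1))K(u)$. Lemma \ref{le:gn} and \eqref{split} then give $W(\tilde v)=o(1)K(u)$. By the triangle inequality for $W^{1/(2+2\sigma)}$,
$$
W(v)\geq W(u)-o(1)K(u)\geq(1-o(1))K(u).
$$
Hence $v(t)$ satisfies \eqref{near}. Applying \eqref{gn} to $v$, we also get $K(v)\geq\frac12K(u)$.

Let $\lambda(t)=2A/K(u(t))$. By Step 1, for each $t\in[0,T_*]$ there exist $z(t)\in\RR^d$ and $\omega(t)\in\RR$ such that
\begin{equation}\label{core}
\int_{B(z(t),\lambda(t))}|v(t)|^2\geq M_c-\eps,\qquad
\int_{|x-z(t)|\geq\lambda(t)}|v(t)|^2\leq2\eps,\qquad
\|\im(e^{-i\omega(t)}v(t))\|_{L^2}\leq\eps .
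\end{equation}
No regularity of $z$ or $\omega$ will be needed.

\medskip
\noindent\textbf{Step 3.} Construction of a slowly moving center.
We claim that for all $s,t\in[0,T_*]$,
\begin{equation}\label{zz}
|z(t)-z(s)|\leq C_1\eps|t-s|+4\lambda(t)+4\lambda(s).
\end{equation}
Let $\ell=\frac14|z(t)-z(s)|$. We may assume $\ell>\lambda(t)+\lambda(s)$. Then $\Phi=\theta_{z(s),\ell}$ equals $1$ on $B(z(s),\lambda(s))$ and $0$ on $B(z(t),\lambda(t))$. By \eqref{core},
\begin{equation}\label{loss}
\int\Phi|v(s)|^2-\int\Phi|v(t)|^2\geq M_c-3\eps\geq\tfrac34M_c .
\end{equation}
The operator $[H,\Phi]$ is real and antisymmetric. If $e^{-i\omega}v=v_1+iv_2$ with $v_1,v_2$ real, we thus have
$$
|([H,\Phi]v|v)|=2|([H,\Phi]v_1|v_2)|\leq\frac{C\sqrt{M_c}\,\eps}\ell
$$
at every time, by \eqref{comm} and \eqref{core}. From \eqref{eqv}, the time derivative of $\int\Phi|v|^2$ is therefore bounded in absolute value by $C\sqrt{M_c}\,\eps/\ell+CN/L$. For $L$ large, $CNT_*/L\leq M_c/4$. Then \eqref{loss} gives $\frac12M_c\leq C\sqrt{M_c}\,\eps|t-s|/\ell$, which proves \eqref{zz}.

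In the spirit of McShane's extension formula, we define, for $j=1,\dots,d$,
$$
X_j(t)=\inf_{s\in[0,T_*]}\big(z_j(s)+4\lambda(s)+C_1\eps|t-s|\big).
$$
Taking $s=t$ gives $X_j(t)\leq z_j(t)+4\lambda(t)$, and \eqref{zz} gives $X_j(t)\geq z_j(t)-4\lambda(t)$. Each $X_j$ is $C_1\eps$-Lipschitz. Hence $X$ is $\kappa$-Lipschitz, and
\begin{equation}\label{Xz}
|X(t)-z(t)|\leq4\sqrt d\,\lambda(t).
\end{equation}

\medskip
\noindent\textbf{Step 4.} Conclusion.
Let $|a-X(t)|\geq A'/K(u(t))=2(1+4\sqrt d)\lambda(t)$, and let
$$
B=B\big(a,\tfrac12\min(|a-X(t)|,R_0)\big).
$$
By \eqref{Xz}, $B$ does not meet $B(z(t),\lambda(t))$. Its radius is at most $L/8$. From \eqref{core} and \eqref{split},
$$
\int_B|u(t)|^2\leq2\int_B|v(t)|^2+2\int_B|\tilde v(t)|^2\leq4\eps+o(1)\leq\frac{M_c}4 .
$$
Thus $u(t)$ has a single core at $X(t)$ with parameters $(\mu,A',\frac12,R_0)$, for all $t\in[0,T_*]$. This contradicts Proposition \ref{PR:2}. So $T_n<T_*$ for $n$ large. The proofs of Lemma \ref{le:main} and Theorem \ref{TH1} are complete.
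\end{proof}

\end{document}
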